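\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hh}{\dot H^{1/2}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Large 3D finite depth capillary waves]{Large data dispersion for the 3D finite depth capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of arbitrary size of the $3D$ finite depth capillary waves system, over a localized bottom of arbitrary size. We prove that every bounded global solution disperses: along a set of times of density one, the elevation, the slope and the velocity tend to zero uniformly in space. This is a soliton resolution theorem, in the sense of time density, in which only radiation is left. The results have the following features.
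\begin{enumerate}
\item[$\bullet$] The main tool is an interaction Morawetz estimate for the kinetic energy density on the bottom. It needs no smallness, and no control of the solution beyond the energy, the depth, the slope and the $\Hh$ norm of the elevation.
\item[$\bullet$] The estimate comes from the $Q(u,\bar u)$ type term without null structure, which is the main obstacle in the small data theory. We use that this term has a sign in the full nonlinear system.
\item[$\bullet$] The same sign forces the $L^2$ norm of the potential of every nontrivial bounded solution to grow at least like $(\log t)^{1/2}$. Hence still water is the only trajectory that is bounded in the usual inhomogeneous Sobolev space.
\end{enumerate}
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The set-up of the problem and previous results}
Consider an incompressible, inviscid and irrotational fluid in
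\[
\Omega(t)=\{(x,y):x\in\R^2,\ -1+b(x)<y<h(t,x)\}.
\]
The bottom is given by a fixed function $b\in H^\infty(\R^2)$, which need not be small. The depth is $d=1+h-b$. There is no gravity, and the surface tension coefficient is $1$. The velocity potential $\phi$ is harmonic in $\Omega(t)$ and has zero normal derivative on the bottom. Its trace $\psi$ on the surface and the elevation $h$ solve
\begin{equation}\label{ww}
\p_th=G(h)\psi,\qquad \p_t\psi=H(h)-N,
\end{equation}
where $\nabla=\nabla_x$, $G(h)\psi=(\p_y\phi-\nabla h\cdot\nabla\phi)|_{y=h}$, $W=\sqrt{1+|\nabla h|^2}$, and
\[
H(h)=\nabla\cdot\frac{\nabla h}{W},\qquad N=\frac12|\nabla\psi|^2-\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2W^2}.
\]
The conserved energy is $\mathcal H=\int\E\,dx$, with
\[
\E=K+W-1,\qquad K=\frac12\int_{-1+b}^h|\nabla_{x,y}\phi|^2\,dy .
\]
The central object of this paper is the kinetic energy density on the bottom,
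\[
F(t,x)=\frac12|\nabla_{x,y}\phi|^2\big(t,x,-1+b(x)\big).
\]

\medskip
\noindent$\bullet$\quad Previous results on local existence and on small solutions.

For the local theory in finite depth we refer to Alazard--Burq--Zuily \cite{ABZ} and Lannes \cite{La}. In infinite depth, small localized $3D$ waves are global by Germain--Masmoudi--Shatah \cite{GMS1,GMS2}, Wu \cite{Wu} and Deng--Ionescu--Pausader--Pusateri \cite{DIPP}. Ifrim--Pineau--Tataru \cite{IPT} recently removed the localization for gravity waves. Above a flat bottom, Wang treated gravity waves \cite{Wa2} and capillary waves \cite{Wa}. The last paper is our starting point. It proves that small localized solutions of \eqref{ww} with $b=0$ are global and decay, and deduces that there are no small traveling waves. It leaves open what large solutions do.

\medskip
\noindent$\bullet$\quad Previous results on large solutions.

Large solutions of the free boundary Euler equations can form singularities \cite{CCFGG,CS}. For a dispersive equation with this property, the natural problem is to describe the global solutions that stay bounded. They are expected to split into localized structures and radiation; see \cite{DJKM,Tao} for semilinear equations.

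For water waves, the rigidity theorems without smallness concern steady motion. Solitary capillary waves in $2D$ were excluded by Ifrim--Tataru \cite{IT} in infinite depth and by Ifrim--Pineau--Tataru--Taylor \cite{IPTT} in finite depth. Solitary gravity waves in $3D$ were excluded by Lokharu--Nilsson \cite{LN}, after earlier work of Craig \cite{Cr}. When both forces act, $3D$ solitary waves exist \cite{GS,BGSW,BGW}. For unsteady motion, Alazard--Ifrim--Tataru \cite{AIT1,AIT2} proved Morawetz inequalities for solutions of the $2D$ problem that stay small, and Alazard--Zuily \cite{AZ} proved virial identities for solutions of any size. We know of no previous dispersion theorem for large solutions of a $3D$ water waves system.

\subsection{Main difficulties for large solutions}
The proofs of small data decay compare the solution with a linear wave. For large data there is no such comparison, and normal forms are not available. One would like to use a monotonicity formula instead, but the virial identities contain terms of both signs when the slope is large. Moreover, a coherent structure need not be steady. It may oscillate, split, and move along an unknown path, while \eqref{ww} has no Galilean invariance that would bring it to rest.

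\subsection{Main results}
By a solution on an interval $I$ we mean a solution of \eqref{ww} with $(h,\nabla\psi)\in C(I;H^5\times H^3)$ and $\inf_x d>0$ at each time. It is nontrivial if $\mathcal H>0$. We use two bounds, in which $M$ is arbitrary:
\begin{gather}
M^{-1}\le d\le M,\qquad |\nabla h|\le M,\qquad \mathcal H\le M,\tag{A}\label{A}\\
\|\nabla h\|_{H^4}+\|\nabla\psi\|_{H^3}\le M.\tag{B}\label{B}
\end{gather}
A solution on $[0,\infty)$ is called \emph{bounded} if \eqref{A} and \eqref{B} hold for all $t$, with some $M$, and $\sup_t\|h(t)\|_{\Hh}<\infty$. The small solutions of \cite{Wa} are bounded, by the uniform estimate of the $Z_1$ norm proved there. A set $\mathcal T\subset[0,\infty)$ has density one if $|\mathcal T\cap[0,T]|/T\to1$.

\begin{thm}\label{main}
For every bounded solution there is a set $\mathcal T$ of density one such that, as $t\to\infty$ in $\mathcal T$,
\begin{equation}\label{decay}
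\|h(t)\|_{W^{1,\infty}}+\|\nabla_{x,y}\phi(t)\|_{L^\infty(\Omega(t))}+\sup_{x_0\in\R^2}\int_{B(x_0,t^{1/50})}\E(t,x)\,dx\longrightarrow0 .
\end{equation}
If $b=0$, the solution is also asymptotically linear in the energy norm. Namely, put $G_0=|D|\tanh|D|$, $\Lambda=|D|G_0^{1/2}$ and $U=|D|h+iG_0^{1/2}\psi$. Then for every $\ell>0$,
\begin{equation}\label{linear}
\sup_{0\le s\le\ell}\|U(t+s)-e^{-is\Lambda}U(t)\|_{L^2}\longrightarrow0\qquad\text{as $t\to\infty$ in $\mathcal T$}.
\end{equation}
\end{thm}

Thus no part of a bounded solution can stay coherent, however it moves. This excludes breathers, quasi-periodic localized waves, waves trapped by the bottom and multi-solitons, alone or accompanied by radiation. With gravity the statement is false, because of the solitary waves cited above.

Theorem \ref{main} follows from a quantitative estimate on finite time intervals.

\begin{thm}\label{quant}
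Let $T\ge2$. Assume that a solution on $[0,T]$ satisfies \eqref{A}, \eqref{B} and $\|h(t)\|_{\Hh}\le X$, where $X\ge1$. Then for every $\delta>0$,
\[
\Big|\Big\{t\in[0,T]:\ \sup_{x_0}\int_{B(x_0,T^{1/50})}\E(t,x)\,dx\ge\delta\Big\}\Big|\le C(M,b,\delta)\,\frac{X^2\,T}{\log T}.
\]
\end{thm}

Behind it is the following a priori estimate, which does not use \eqref{B}.

\begin{thm}[Interaction Morawetz estimate]\label{mor}
Let $T\ge2$, and assume that a solution on $[0,T]$ satisfies \eqref{A}. Then
\begin{equation}\label{morawetz}
\int_{\mathcal D_T}\frac{F(t,x)F(t',x')}{1+|x-x'|+|t-t'|^{1/2}}\,dx\,dx'\,dt\,dt'\le C(M,b)\int_0^T\big(1+\|h(t)\|_{\Hh}^2\big)\,dt,
\end{equation}
where $\mathcal D_T$ is the set on which $t,t'\in[0,T]$ and $|x-x'|^2+|t-t'|\le T^{1/10}$.
\end{thm}

Without any assumption on the $\Hh$ norm, the energy still leaves every compact set.

\begin{thm}\label{local}
Assume that a solution on $[0,\infty)$ satisfies \eqref{A} and \eqref{B}. Then
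\[
\lim_{T\to\infty}\frac1T\int_0^T\int_{B(0,r)}\E\,dx\,dt=0\qquad\text{for every }r>0.
\]
If $b$, $h$ and $\psi$ are radial, then $\|\nabla h(t)\|_{L^\infty}+\|\nabla_{x,y}\phi(t)\|_{L^\infty}\to0$ along a set of density one.
\end{thm}

Our last result shows that the low frequencies of a nontrivial solution always grow.

\begin{thm}\label{growth}
For every nontrivial bounded solution with $\psi(0)\in L^2$,
\[
\liminf_{t\to\infty}\frac{\|\psi(t)\|_{L^2}^2}{\log t}>0,\qquad \limsup_{t\to\infty}\,t^{1/2}\|(h,\psi)(t)\|_{L^\infty}>0 .
\]
In particular, the only solution on $[0,\infty)$ that is bounded in $H^5\times H^4$ and has depth bounded below is $h=\psi=0$.
\end{thm}

\begin{remark}
In \cite{Wa} it is argued heuristically that a logarithmic growth and a decay as slow as $t^{-1/2}$ may occur. Theorem \ref{growth} shows that they occur for every nontrivial solution constructed there. It also shows that those solutions cannot scatter in a norm that controls $\|\psi\|_{L^2}$.
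\end{remark}

\begin{remark}
We do not prove that large solutions are global or bounded. We also do not prove that they converge to a single linear solution, or that the exceptional times in Theorem \ref{main} can be removed. The $\Hh$ bound is a hypothesis at low frequencies that is not implied by the conservation of energy. By Theorem \ref{quant}, the energy in balls of radius $t^{1/50}$ still tends to zero in density if $\|h(t)\|_{\Hh}^2=o(\log t)$.
\end{remark}

\subsection{Main ideas of the proof}
The second equation of \eqref{ww} can be written exactly as
\begin{equation}\label{idea}
\p_t\psi=\Delta h-F+\nabla\cdot\mathcal R_1,\qquad F\ge0,\qquad\|\mathcal R_1\|_{L^1}\le\mathcal H .
\end{equation}
This is a Rellich identity, of the type used by Benjamin--Olver \cite{BO} and in \cite{AZ}. The term $F$ is absent in infinite depth. At quadratic order it is the term without null structure in \cite{Wa}, and it belongs to the mean flow forcing described in \cite{LS}. At low frequencies $\p_th\approx-\Delta\psi$, so $h+i\psi$ solves a Schr\"odinger equation with a source of one sign.

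\subsubsection{The wake of a coherent structure}
Here is the heuristic picture. Let a unit source move with unit speed. At distance $\lambda^2$ behind it, it leaves a wake of width $\lambda$ and height $\lambda^{-1}$. This wake has $\Hh$ norm of size one for each dyadic $\lambda$, so the total norm diverges logarithmically. For a steady source this resembles Gravejat's obstruction to supersonic traveling waves of the Gross--Pitaevskii equation \cite{Gr}.

To treat an unknown path, we use a quadratic functional, in the spirit of the interaction Morawetz estimates of \cite{CKSTT}. We average $F$ over parabolic cubes of size $\lambda$. The equations control the part of this average at frequencies near $\lambda^{-1}$, but not the lower frequencies. Since $F\ge0$, that remaining part is bounded by a small multiple of the same average at a larger scale. Iterating this bound gives Theorem \ref{mor}. The sign of a source is also the basis of the test function method for Schr\"odinger equations without gauge invariance \cite{IW}.

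\subsubsection{From the bottom to the surface}
Energy that lies in a ball of radius $R$ stays near it for a time comparable to $R$. During this time a fixed part of it is kinetic, and by unique continuation a fixed part of the kinetic energy is visible on the bottom. Hence concentration at a positive proportion of times makes the left side of \eqref{morawetz} of size $T\log T$.

\subsection{The outline of this paper}
Section \ref{sec2} contains the exact identities. In Section \ref{sec3} we prove Theorem \ref{mor}. In Section \ref{sec4} we bound $F$ from below in terms of the energy. Theorems \ref{main}, \ref{quant} and \ref{local} are proved in Section \ref{sec5}, and Theorem \ref{growth} in Section \ref{sec6}.

\section{Preliminary}\label{sec2}
The constants in $\lesssim$, and the constants $c$ and $C$, depend only on $M$ and $b$ unless we say otherwise. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$ and $\widehat f$ for the Fourier transform in $x$. Dyadic numbers are powers of $2$. Define
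\[
Q=\int_{-1+b}^h\nabla\phi\,dy,\qquad S=\int_{-1+b}^h\p_y\phi\,\nabla\phi\,dy,\qquad \bar\phi=\frac1d\int_{-1+b}^h\phi\,dy .
\]
Then $|S|\le K$ and $|Q|^2\le2dK$.

\begin{lemma}\label{ident}
Every solution satisfies
\begin{equation}\label{cons}
\p_th=-\nabla\cdot Q,\qquad \p_t\psi=\nabla\cdot\Big(\frac{\nabla h}W-S\Big)-F .
\end{equation}
Consequently \eqref{idea} holds. Under \eqref{A} we also have $\|F(t)\|_1\lesssim1$.
\end{lemma}

\begin{proof}
For a divergence free field $Z=(Z',Z_3)$ in $\Omega(t)$, the Leibniz rule gives
\[
\nabla\cdot\int_{-1+b}^hZ'\,dy=-(Z_3-Z'\cdot\nabla h)\big|_{y=h}+(Z_3-Z'\cdot\nabla b)\big|_{y=-1+b}.
\]
The choice $Z=\nabla_{x,y}\phi$ gives the first equation. Next take
\[
Z=\Big(\p_y\phi\,\nabla\phi,\ \tfrac12\big((\p_y\phi)^2-|\nabla\phi|^2\big)\Big),
\]
which is divergence free because $\phi$ is harmonic. On the surface $\nabla\psi=\nabla\phi+\p_y\phi\nabla h$, so
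\begin{equation}\label{N}
N=\tfrac12|\nabla\phi|^2+\p_y\phi\,\nabla\phi\cdot\nabla h-\tfrac12(\p_y\phi)^2=-(Z_3-Z'\cdot\nabla h).
\end{equation}
On the bottom $\p_y\phi=\nabla\phi\cdot\nabla b$, so $Z_3-Z'\cdot\nabla b=-F$. Hence $\nabla\cdot S=N-F$, which is the second equation. Put $\mathcal R_1=(W^{-1}-1)\nabla h-S$. Then $|\mathcal R_1|\le W-1+K=\E$, and \eqref{idea} follows.

Finally, let $\theta$ be a smooth function of $y+1-b(x)$ that equals $1$ at $0$ and vanishes on $[M^{-1},\infty)$. The divergence theorem gives $\int F\,dx=\int_{\Omega}\nabla_{x,y}\theta\cdot Z\lesssim\mathcal H$.
\end{proof}

The next lemma eliminates $\psi$, for which we have no bound at low frequencies.

\begin{lemma}\label{second}
Under \eqref{A} we have, at nonzero frequencies,
\begin{equation}\label{Feq}
F=\Delta h+\Delta^{-1}\p_t^2h-\Delta^{-1}\nabla\cdot\p_t\mathcal R_2-\p_t\mathcal R_3+\nabla\cdot\mathcal R_1,
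\end{equation}
where
\begin{equation}\label{rem}
\|\mathcal R_1\|_1+\|\mathcal R_3\|_2\lesssim1,\qquad\|\mathcal R_2\|_{\dot H^{-1/2}}\lesssim1+\|h\|_{\Hh}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_b$ be the trace of $\phi$ on the bottom. Differentiating $d\,\bar\phi=\int\phi\,dy$ in $x$ gives
\[
d\,\nabla\bar\phi=Q+(\psi-\bar\phi)\nabla h-(\phi_b-\bar\phi)\nabla b .
\]
Define $\mathcal R_2=\nabla\bar\phi-Q$ and $\mathcal R_3=\psi-\bar\phi$. Since $|\psi-\bar\phi|+|\phi_b-\bar\phi|\lesssim\int|\p_y\phi|\,dy\lesssim K^{1/2}$ and $1-d=b-h$, we have
\[
|\mathcal R_3|\lesssim K^{1/2},\qquad|\mathcal R_2|\lesssim\big(|h|+|\nabla h|+|b|+|\nabla b|\big)K^{1/2}.
\]
By \eqref{A}, $\nabla h$ is bounded in $L^2\cap L^\infty$. Hence $\|\mathcal R_2\|_{4/3}\lesssim1+\|h\|_4$. The embeddings $\Hh\subset L^4$ and $L^{4/3}\subset\dot H^{-1/2}$ give \eqref{rem}. By \eqref{cons}, $\Delta\bar\phi=\nabla\cdot\mathcal R_2-\p_th$. Inserting $\psi=\bar\phi+\mathcal R_3$ in \eqref{idea} gives \eqref{Feq}.
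\end{proof}

\begin{lemma}\label{regular}
Under \eqref{A} and \eqref{B},
\begin{equation}\label{ell}
\|\nabla_{x,y}\phi\|_{H^2(\Omega)}+\|\nabla_{x,y}\phi\|_{C^{1/2}(\overline\Omega)}+\|S\|_2+\|\p_th\|_2+\|\p_t\psi\|_2\lesssim1 .
\end{equation}
For every bounded Lipschitz function $\zeta(x)$,
\begin{equation}\label{speed}
\Big|\frac d{dt}\int\zeta\,\E\,dx\Big|\lesssim\|\nabla\zeta\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Regard $\psi$ as a function on $\Omega$ that is independent of $y$. The Dirichlet principle and the Poincar\'e inequality in $y$ bound $\phi-\psi$ in $H^1(\Omega)$. Both boundaries are uniformly $C^3$. Standard elliptic estimates on columns of unit width, summed over the columns, then bound $\phi-\psi$ in $H^3(\Omega)$. The other bounds in \eqref{ell} follow from the Sobolev and trace inequalities, \eqref{ww} and \eqref{N}.

By \eqref{N}, the second equation of \eqref{ww} is the Bernoulli condition
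\[
\p_t\phi=H(h)-\tfrac12|\nabla_{x,y}\phi|^2\qquad\text{on }y=h .
\]
The right side, as a function on $\Omega$, is bounded in $H^1(\Omega)$. The function $\p_t\phi$ is harmonic and has zero normal derivative on the bottom. The Dirichlet principle and the Poincar\'e inequality give $\|\p_t\phi\|_{L^2(\Omega)}\lesssim1$. The Bernoulli condition also gives
\[
\p_tK=\nabla\cdot\int_{-1+b}^h\p_t\phi\,\nabla\phi\,dy+H(h)\p_th,\qquad \p_tW=\nabla\cdot\frac{\p_th\,\nabla h}W-H(h)\p_th .
\]
So $\p_t\E$ is the divergence of a field that is bounded in $L^1$, and \eqref{speed} follows.
\end{proof}

\section{The interaction Morawetz estimate}\label{sec3}
In this section we assume only \eqref{A} and prove Theorem \ref{mor}. For bounded $T$ the theorem follows from $\|F\|_1\lesssim1$, so let $T$ be large. Extend $F$ by zero for $t\notin[0,T]$, and denote the integral on the right side of \eqref{morawetz} by
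\[
Y^2=\int_0^T\big(1+\|h\|_{\Hh}^2\big)\,dt\ge T .
\]
Fix an even function $\rho\in C_c^\infty(-1,1)$ that is nonincreasing on $[0,1)$ and equals $1$ on $[0,3/4]$. Then $\varrho=\rho*\rho$ is even, nonnegative and nonincreasing on $[0,\infty)$, and $\varrho(1)>0$. For $\lambda\ge1$ define
\[
F_\lambda(t)=\int\rho\Big(\frac{t-t'}{\lambda^2}\Big)F(t')\,dt',\qquad a(\lambda)=\lambda^{-1/2}\|e^{\lambda^2\Delta}F_\lambda\|_{L^2(\R\times\R^2)} .
\]
For any $\mu>0$, expanding the square gives
\begin{equation}\label{square}
\|e^{\mu^2\Delta}F_\lambda\|_{L^2_{t,x}}^2=\frac{\lambda^2}{8\pi\mu^2}\int F(t,x)F(t',x')\,\varrho\Big(\frac{t-t'}{\lambda^2}\Big)e^{-\frac{|x-x'|^2}{8\mu^2}}\,dx\,dx'\,dt\,dt' .
\end{equation}
Let $\Pi_\mu$ be the Fourier projection onto $|\xi|\le\mu^{-1}$. For $L\ge1$ put
\[
\varepsilon(\lambda,L)=\lambda^{-1/2}\|e^{\lambda^2\Delta}(1-\Pi_{L\lambda})F_\lambda\|_{L^2_{t,x}} .
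\]

\subsection{The low frequency part}
Here we use the sign of $F$.

\begin{lemma}\label{low}
For all $\lambda,L\ge1$,
\[
a(\lambda)\le\varepsilon(\lambda,L)+\min\big\{3L^{-1/2}a(L\lambda),\ CL^{-1}\lambda^{1/2}T^{1/2}\big\}.
\]
\end{lemma}

\begin{proof}
We have to bound $\lambda^{-1/2}\|\Pi_{L\lambda}F_\lambda\|_{L^2_{t,x}}$. By Plancherel,
\[
\|\Pi_{L\lambda}F_\lambda\|_{L^2_{t,x}}\le3\|e^{L^2\lambda^2\Delta}F_\lambda\|_{L^2_{t,x}} .
\]
Since $F\ge0$ and $\varrho(t/\lambda^2)\le\varrho(t/(L\lambda)^2)$, formula \eqref{square} gives
\[
\|e^{L^2\lambda^2\Delta}F_\lambda\|^2_{L^2_{t,x}}\le L^{-2}\|e^{L^2\lambda^2\Delta}F_{L\lambda}\|^2_{L^2_{t,x}}=L^{-1}\lambda\,a(L\lambda)^2 .
\]
This proves the first bound. The second follows from $\|\Pi_{L\lambda}F(t)\|_2\lesssim(L\lambda)^{-1}\|F(t)\|_1$ and Young's inequality in time.
\end{proof}

\subsection{The high frequency part}
Here we use the equations.

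\begin{lemma}\label{high}
For $1\le\lambda\le T^{1/4}$ and $L\ge1$ we have $\varepsilon(\lambda,L)\lesssim L^{5/2}Y$. For every fixed $L\ge2$,
\begin{equation}\label{sumeps}
\sum_{j\ge0,\ L^j\le T^{1/4}}\varepsilon(L^j,L)^2\le C_LY^2 .
\end{equation}
\end{lemma}

\begin{proof}
Outside $[\lambda^2,T-\lambda^2]$, the function $F_\lambda$ is supported in a set of times of measure at most $4\lambda^2$. For all $t$ we have $\|e^{\lambda^2\Delta}F_\lambda(t)\|_2\lesssim\lambda$. So these times contribute $O(\lambda^3)$ to $\varepsilon(\lambda,L)^2$.

For $t\in[\lambda^2,T-\lambda^2]$ we insert \eqref{Feq} and move the time derivatives onto $\rho$. The $n$-th derivative of $\rho(t/\lambda^2)$ has $L^1$ norm $O(\lambda^{2-2n})$. By Young's inequality in time, the contribution to $\varepsilon(\lambda,L)^2$ is at most a constant times
\begin{multline*}
\frac1\lambda\int_0^T\int_{L\lambda|\xi|\ge1}e^{-2\lambda^2|\xi|^2}\Big[\big(\lambda^2|\xi|^2+\lambda^{-2}|\xi|^{-2}\big)^2|\widehat h|^2+|\xi|^{-2}|\widehat{\mathcal R_2}|^2\\
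+|\widehat{\mathcal R_3}|^2+\lambda^4|\xi|^2|\widehat{\mathcal R_1}|^2\Big]\,d\xi\,dt .
\end{multline*}
By \eqref{rem}, the last two terms contribute $O(T/\lambda)$. Put
\[
w_L(z)=\mathbf 1_{\{z\ge1/L\}}\,z^{-1}(z^2+z^{-2})^2e^{-2z^2}.
\]
We have shown that
\[
\varepsilon(\lambda,L)^2\lesssim\int_0^T\int w_L(\lambda|\xi|)\Big(|\xi||\widehat h|^2+|\xi|^{-1}|\widehat{\mathcal R_2}|^2\Big)\,d\xi\,dt+\frac T\lambda+\lambda^3 .
\]
Now $w_L\lesssim L^5$, and for $L\ge2$ the sum $\sum_jw_L(L^jz)$ is bounded by $C_L$ uniformly in $z$. Both claims follow from \eqref{rem}.
\end{proof}

\subsection{Proof of Theorem \ref{mor}}
Let $L_0=3^{20}$, so that $3L_0^{-1/2}=L_0^{-9/20}$. Put $\lambda_j=L_0^j$, and let $J$ be the largest integer with $\lambda_J\le T^{1/4}$. At the last scale we use the second bound of Lemma \ref{low} with $L=\lambda_J^{1/7}$. Together with Lemma \ref{high}, this gives
\[
a(\lambda_J)\lesssim\big(L^{5/2}+L^{-1}\lambda_J^{1/2}\big)Y\lesssim\lambda_J^{5/14}Y .
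\]
At the other scales we use the first bound with $L=L_0$. By iteration, for $j<J$,
\[
a(\lambda_j)\le\sum_{i=j}^{J-1}L_0^{-\frac9{20}(i-j)}\varepsilon(\lambda_i,L_0)+C\Big(\frac{\lambda_j}{\lambda_J}\Big)^{9/20}\lambda_J^{5/14}\,Y .
\]
Consider the indices $j$ with $\lambda_j\le3L_0T^{1/20}$. They satisfy $j<J$ and $\lambda_j\lesssim\lambda_J^{1/5}$. Since $\frac45\cdot\frac9{20}>\frac5{14}$, the last term is $O(Y)$ for these $j$, and it is geometric in $j$. Young's inequality for sequences and \eqref{sumeps} give
\begin{equation}\label{suma}
\sum_{\lambda_j\le3L_0T^{1/20}}a(\lambda_j)^2\lesssim Y^2 .
\end{equation}

At a point of $\mathcal D_T$, the number $D=1+|x-x'|+|t-t'|^{1/2}$ is at most $3T^{1/20}$. Choose $j$ with $D\le\lambda_j<L_0D$. By \eqref{square}, the kernel of the quadratic form $a(\lambda_j)^2$ is at least $c/D$ at that point. All these kernels are nonnegative, and so is $F$. Hence \eqref{suma} implies \eqref{morawetz}. \qed

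\medskip
We shall use the estimate in the following form. For $A\ge1$ and $T$ large in terms of $A$,
\begin{equation}\label{dyadic}
\sum_{\substack{1\le R\le T^{1/25}\\R\text{ dyadic}}}\frac1R\int_{|t-t'|\le R,\ |x-x'|\le AR}F(t,x)F(t',x')\,dx\,dx'\,dt\,dt'\le C_AY^2 .
\end{equation}
Indeed, the kernel on the left is supported in $\mathcal D_T$ and is at most $C_A$ times the kernel in \eqref{morawetz}.

\section{The lower bound on the bottom velocity}\label{sec4}
From now on we assume \eqref{A} and \eqref{B}.

\subsection{The kinetic energy}
\begin{lemma}\label{uc}
For every $\delta>0$ there is $C_\delta$ such that, at each time and for every Lipschitz function $0\le\zeta\le1$,
\begin{equation}\label{kin}
\int\zeta K\,dx\le\delta+C_\delta\int\zeta F\,dx+C_\delta\|\nabla\zeta\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
We first prove that for all $x_0$ and $t$,
\begin{equation}\label{column}
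\int_{B(x_0,1)}K\,dx\le\delta\,\|\nabla_{x,y}\phi\|^2_{H^1(\Omega\cap\{|x-x_0|<2\})}+C_\delta\int_{B(x_0,2)}F\,dx .
\end{equation}
Suppose that this fails for some $\delta$. After translation and normalization, we obtain domains
\[
D_n=\{|x|<2,\ b_n(x)<y<h_n(x)\}
\]
and fields $u_n$ on $D_n$ with the following properties. The functions $b_n,h_n$ are uniformly bounded and uniformly Lipschitz, and $M^{-1}\le h_n-b_n\le M$. The fields $u_n$ are divergence free and curl free, with $\|u_n\|_{H^1(D_n)}=1$. Their traces on the bottom tend to zero in $L^2$, and $\int_{D_n}|u_n|^2\ge\delta$.

Pass to a subsequence along which $b_n$ and $h_n$ converge uniformly, and let $D$ be the limit domain. The components of $u_n$ are harmonic, so we may assume that $u_n\to u$ locally uniformly in $D$. Pull back $u_n$ to $B(0,2)\times(0,1)$ by the maps $(x,z)\mapsto(x,b_n+z(h_n-b_n))$, which are uniformly bi-Lipschitz. The pulled back fields converge to the pull back of $u$, weakly in $H^1$ and hence strongly in $L^2$. Therefore $u\in H^1(D)$ is nonzero and has zero trace on the bottom.

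Extend $u$ by zero below the bottom. The extension is in $H^1$ and is divergence free and curl free, so it is harmonic. It vanishes on an open set, hence everywhere. This contradiction proves \eqref{column}.

Now multiply \eqref{column} by $\zeta(x_0)$ and integrate in $x_0$. By \eqref{ell}, the first term on the right contributes $O(\delta)$. Since $K$ and $F$ are bounded in $L^1$, replacing $\zeta(x_0)$ by $\zeta(x)$ in the other two terms costs $C_\delta\|\nabla\zeta\|_\infty$. This gives \eqref{kin} after changing $\delta$.
\end{proof}

\subsection{The full energy}
\begin{proposition}\label{observe}
For every $\delta>0$ there are constants $c_\delta>0$ and $A_\delta\ge1$ with the following property. Let $X\ge1$ and $R\ge A_\delta X^4$. Assume that the solution exists on $[t_0,t_0+R]$, that $\|h\|_{\Hh}\le X$ there, and that
\[
\int_{B(x_0,R)}\E(t_0,x)\,dx\ge\delta .
\]
Then
\[
\int_{t_0}^{t_0+R}\int_{B(x_0,A_\delta R)}F\,dx\,dt\ge c_\delta R .
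\]
\end{proposition}

\begin{proof}
We may assume $\delta\le1$. Fix a Schwartz function $0\le\zeta_0\le1$ that is at least $1/2$ on the unit ball and has spectrum in the unit ball. Put $\zeta(x)=\zeta_0((x-x_0)/R)$. By \eqref{speed}, there is $0<c\le1$ such that
\begin{equation}\label{stay}
\int\zeta\,\E\,dx\ge\frac\delta4\qquad\text{for }t\in I=[t_0,t_0+c\delta R].
\end{equation}

Let $2/R\le\nu\le1$. Let $P$ be a smooth Fourier cutoff at scale $\nu$, equal to $1$ for $|\xi|\le\nu$ and to $0$ for $|\xi|\ge2\nu$. Put $\tilde h=(1-P)h$ and $\tilde Q=(1-P)Q$. Then
\[
\|\nabla Ph\|_2\lesssim\nu^{1/2}X,\qquad\|\tilde h\|_2\lesssim\nu^{-1},\qquad\|\tilde h\|_{W^{1,\infty}}\lesssim1 .
\]
Let $\tilde\psi$ be the Fourier projection of $\psi$ onto $|\xi|\ge\nu/2$. It satisfies $\|\nabla\tilde\psi\|_2+\nu\|\tilde\psi\|_2\lesssim1$. The spectrum of $\zeta\tilde h$ lies in $|\xi|\ge\nu/2$, so $\int\zeta\tilde h\,\p_t\psi=\int\zeta\tilde h\,\p_t\tilde\psi$. Multiply the second equation of \eqref{cons} by $\zeta\tilde h$, and use $\p_t\tilde h=-\nabla\cdot\tilde Q$. We obtain
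\begin{align*}
\int\zeta\frac{|\nabla h|^2}W={}&\int\big(\zeta\nabla Ph-\tilde h\nabla\zeta\big)\cdot\frac{\nabla h}W+\int\nabla(\zeta\tilde h)\cdot S-\int\zeta\tilde hF\\
&+\int\tilde Q\cdot\nabla(\zeta\tilde\psi)-\frac d{dt}\int\zeta\tilde h\tilde\psi .
\end{align*}
The first integral on the right is $O(\nu^{1/2}X+(\nu R)^{-1})$. The next two are bounded by $C\int\zeta(K+F)+C/R$. The commutator $[\zeta,P]$ has norm $O((\nu R)^{-1})$ on $L^2$, so
\[
\Big|\int\tilde Q\cdot\nabla(\zeta\tilde\psi)\Big|\lesssim\|\zeta\tilde Q\|_2+\frac1{\nu R}\lesssim\Big(\int\zeta K\Big)^{1/2}+\frac1{\nu R}.
\]
Finally, $|\int\zeta\tilde h\tilde\psi|\lesssim\nu^{-2}$.

Let $\kappa$ be the average of $\int\zeta(K+F)\,dx$ over $I$. Since $W-1\le|\nabla h|^2/W$, averaging over $I$ and using \eqref{stay} gives
\[
\delta\lesssim\nu^{1/2}X+\frac1{\delta\nu^2R}+\kappa+\kappa^{1/2}.
\]
Choose $\nu$ to be a small multiple of $\delta^2X^{-2}$. If $A_\delta$ is large, then $\nu\ge2/R$ and the first two terms on the right are absorbed. Hence $\kappa\gtrsim\delta^2$.

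Apply Lemma \ref{uc} with a small multiple of $\delta^2$ in place of $\delta$, and enlarge $A_\delta$ so that the last term in \eqref{kin} is absorbed. It follows that the average of $\int\zeta F\,dx$ over $I$ is at least a positive constant that depends only on $M$, $b$ and $\delta$. Since $\|F\|_1\lesssim1$ and $\zeta_0$ tends to zero at infinity, the region $|x-x_0|\ge A_\delta R$ contributes at most half of this constant once $A_\delta$ is large enough.
\end{proof}

\section{The dispersion estimates}\label{sec5}

\subsection{Proof of Theorem \ref{quant}}
We may assume that $T$ is large in terms of $M$, $b$ and $\delta$, and that $X^2\le\log T$. Otherwise the claim is trivial. Let $\mathcal B$ be the set in the theorem, and put $\mathcal B'=\mathcal B\cap[0,T-T^{1/25}]$.

Let $R$ be dyadic with $T^{1/50}\le R\le T^{1/25}$. Then $R\ge A_{\delta/2}X^4$. For every $t_0\in\mathcal B'$, Proposition \ref{observe} applies with $\delta/2$ in place of $\delta$ and some center $x_0$. Squaring its conclusion gives
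\[
c_{\delta/2}^2R^2\le\int_{[t_0,t_0+R]^2}\int_{|x-x'|\le2A_{\delta/2}R}F(t,x)F(t',x')\,dx\,dx'\,dt\,dt' .
\]
Integrate over $t_0\in\mathcal B'$. A given pair $(t,t')$ occurs only if $|t-t'|\le R$, and then only for a set of $t_0$ of measure at most $R$. Hence
\[
c_{\delta/2}^2|\mathcal B'|\le\frac1R\int_{|t-t'|\le R,\ |x-x'|\le2A_{\delta/2}R}F(t,x)F(t',x')\,dx\,dx'\,dt\,dt' .
\]
There are at least $c\log T$ admissible values of $R$. Summing over them and using \eqref{dyadic}, we obtain $|\mathcal B'|\log T\le C_\delta X^2T$. Since $|\mathcal B\setminus\mathcal B'|\le T^{1/25}$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{main}}
Say that a function $f\ge0$ tends to zero in density if $\{f\ge\delta\}$ has density zero for every $\delta>0$. For bounded $f$ this means that its time averages tend to zero. By the usual diagonal argument, countably many such functions tend to zero along a common set of density one.

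By Theorem \ref{quant}, the last term in \eqref{decay} tends to zero in density. The fields $\nabla h$ and $\nabla_{x,y}\phi$ are uniformly bounded in $C^{1/2}$, and $\Omega(t)$ is uniformly Lipschitz. Hence, for $0<\delta\le1$,
\begin{equation}\label{point}
|\nabla h(t,x_0)|+\sup_y|\nabla_{x,y}\phi(t,x_0,y)|\ge\delta\quad\Longrightarrow\quad\int_{B(x_0,1)}\E(t,x)\,dx\ge c\delta^8 .
\end{equation}
Moreover, $\|h\|_\infty^3\lesssim\|h\|_4^2\|\nabla h\|_\infty\lesssim\|h\|_{\Hh}^2\|\nabla h\|_\infty$. Therefore
\[
m(t)=\|h(t)\|_{W^{1,\infty}}+\|\nabla_{x,y}\phi(t)\|_{L^\infty}
\]
tends to zero in density. This proves \eqref{decay}.

Now let $b=0$. From \eqref{ww},
\[
(\p_t+i\Lambda)U=|D|f_1+iG_0^{1/2}f_2,\qquad f_1=(G(h)-G_0)\psi,\qquad f_2=H(h)-\Delta h-N .
\]
By \eqref{B}, \eqref{ell}, \eqref{N} and the trace theorem, $f_1$ and $f_2$ are bounded in $H^{3/2}$, and $\|f_2\|_2\lesssim m$.

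To estimate $f_1$, map $\Omega$ to a flat strip by $y=z+(1+z)h$. Then $\langle G(h)f,f\rangle$ is the minimum, over extensions of $f$, of a Dirichlet integral whose coefficient matrix is $I+O(m)$. Hence
\[
|\langle(G(h)-G_0)f,f\rangle|\lesssim m\|G_0^{1/2}f\|_2^2 .
\]
Polarization gives $\|f_1\|_{H^{-1/2}}\lesssim m\|G_0^{1/2}\psi\|_2\lesssim m$. By interpolation, $\|(f_1,f_2)\|_{H^1}\lesssim m^{1/4}$. By Duhamel's formula, the left side of \eqref{linear} is at most $C\int_t^{t+\ell}m(s)^{1/4}\,ds$. This is bounded and its time averages tend to zero, so it tends to zero in density. Taking all integers $\ell$ and a common set $\mathcal T$ completes the proof. \qed

\subsection{Proof of Theorem \ref{local}}
Write $\langle f\rangle=\limsup_{T\to\infty}T^{-1}\int_0^Tf\,dt$. Fix $\theta\in C_c^\infty(\R^2)$ with $\int\theta=1$. For $L\ge1$ put
\[
\gamma(t)=L^{-2}\int\theta(x/L)\psi(t,x)\,dx,\qquad\psi^L=\psi-\gamma .
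\]
By \eqref{ell}, $|\gamma'|\lesssim L^{-1}$. By the Poincar\'e inequality, for fixed $L$ the function $\psi^L$ is bounded in $H^1$ of any fixed ball, uniformly in time.

Let $\zeta\in C_c^\infty(\R^2)$ with $0\le\zeta\le1$. By \eqref{cons},
\[
\int\zeta F=-\frac d{dt}\int\zeta\psi^L-\gamma'\int\zeta-\int\nabla\zeta\cdot\Big(\frac{\nabla h}W-S\Big).
\]
Average in time and then let $L\to\infty$. This gives $\langle\int\zeta F\rangle\lesssim\|\nabla\zeta\|_2$. In the plane there are logarithmic cutoffs $\zeta$ that equal $1$ on $B(0,r)$ and have $\|\nabla\zeta\|_2$ arbitrarily small. So $\langle\int_{B(0,r)}F\rangle=0$ for all $r$. Lemma \ref{uc}, applied to compactly supported cutoffs with small Lipschitz constant, then gives $\langle\int_{B(0,r)}K\rangle=0$ for all $r$.

For the surface energy, multiply the second equation of \eqref{cons} by $\zeta h$:
\begin{align*}
\int\zeta\frac{|\nabla h|^2}W={}&-\int h\nabla\zeta\cdot\frac{\nabla h}W-\gamma'\int\zeta h-\frac d{dt}\int\zeta h\psi^L\\
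&+\int\nabla(\zeta h)\cdot S-\int\zeta hF+\int Q\cdot\nabla(\zeta\psi^L).
\end{align*}
The last four terms have zero time average, by what we have just proved. Since $h$ is bounded, letting $L\to\infty$ gives $\langle\int\zeta|\nabla h|^2/W\rangle\lesssim\|\nabla\zeta\|_2$. The logarithmic cutoffs complete the proof of the first claim.

In the radial case, a unit ball with center $|x_0|\ge r\ge1$ carries energy at most $C\mathcal H/r$. So the energy in unit balls tends to zero in density, uniformly in the center. The second claim follows from \eqref{point}. \qed

\section{The growth of the low frequency part}\label{sec6}
We prove Theorem \ref{growth}. In this section constants may depend on the solution. Since $\psi(0)\in L^2$ and $\p_t\psi$ is bounded in $L^2$, we have $\psi(t)\in L^2$ for all $t$.

For large $R$, the ball $B(0,R)$ contains half of the energy at time zero. By Proposition \ref{observe}, there are $R_0$, $c$ and a function $0\le\theta\in C_c^\infty(\R^2)$ such that
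\begin{equation}\label{mass}
\int_0^T\int F(t,x)\,\theta(x/R)\,dx\,dt\ge cR\qquad\text{for }R_0\le R\le T .
\end{equation}
On the other hand, \eqref{idea} gives, for every $g\in C_c^\infty(\R^2)$,
\begin{equation}\label{test}
\int_0^T\int Fg\,dx\,dt=\int\big(\psi(0)-\psi(T)\big)g\,dx+\int_0^T\int\big(h\Delta g-\mathcal R_1\cdot\nabla g\big)\,dx\,dt .
\end{equation}

\noindent$\bullet$\quad The growth of the $L^2$ norm.

Let $T$ be large, and let $g(x)=\sum_RR^{-1}\theta(x/R)$, where the sum is over dyadic $R\in[T^{3/4},T]$. Then
\[
\|g\|_2^2\lesssim\log T,\qquad\|g\|_{\dot H^{3/2}}\lesssim T^{-9/8},\qquad\|\nabla g\|_\infty\lesssim T^{-3/2}.
\]
By \eqref{mass}, the left side of \eqref{test} is at least $c\log T$. Since $h$ is bounded in $\Hh$ and $\mathcal R_1$ is bounded in $L^1$, the last integral in \eqref{test} is $O(T^{-1/8})$. Hence
\[
\log T\lesssim\big(\|\psi(0)\|_2+\|\psi(T)\|_2\big)(\log T)^{1/2}+T^{-1/8},
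\]
which is the first claim.

\medskip
\noindent$\bullet$\quad The lower bound on the decay rate.

Suppose that $\|(h,\psi)(t)\|_\infty=o(t^{-1/2})$. Fix $A\ge1$, and take $g(x)=\theta(x/R)$ with $R=AT^{1/2}$. Since $\psi(0)\in L^2$, we have $\int\psi(0)g=o(R)$ as $T\to\infty$. Also $\|\Delta g\|_1\lesssim1$ and $\|\nabla g\|_\infty\lesssim R^{-1}$. So \eqref{mass} and \eqref{test} give
\[
cR\le o(R)+CR^2\|\psi(T)\|_\infty+C\int_0^T\|h(t)\|_\infty\,dt+\frac{CT}R .
\]
Divide by $T^{1/2}$ and let $T\to\infty$. We obtain $cA\le C/A$, which is false for large $A$.

\medskip
Finally, a solution that is bounded in $H^5\times H^4$ and has depth bounded below is bounded in our sense. By the first claim its energy is zero, so $h=\psi=0$. \qed

\end{document}
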